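\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\poly}{\mathrm{poly}}

\begin{document}

\title{Polynomial-time agnostic learning of a classification rule under every product distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose that the best linear classification rule has error $\opt$ and that nothing is known about where its mistakes fall. Fully polynomial-time methods with a dimension-free error bound are available for log-concave covariates and, since recently, for uniform binary covariates. For general independent covariates, the known running time is exponential in a power of the inverse accuracy. We close this gap. For every fixed $\alpha>0$, we attain error $O(\opt^{1-\alpha})+\varepsilon$ in time polynomial in the dimension and in $1/\varepsilon$, under an arbitrary and unknown product distribution. No moment, density, margin or coefficient bound is needed, and the guarantee extends to additive rules. In quasi-polynomial time, the error is within a polylogarithmic factor of $\opt$. The method splits the unknown score into a within-subspace part, spanned by a few pilot scores, and an against-subspace part. The pilot scores are learned jointly with sample weights, so that the number of scales in the unknown rule has no effect on the error.
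\end{abstract}

\section{Introduction}
\label{sec:intro}

The covariates of a classification problem are often of very different kinds. Rare indicators, counts and heavy-tailed measurements appear side by side, and the outcome seldom follows a linear rule exactly. Agnostic learning addresses the second difficulty by leaving the outcome unrestricted and comparing the learned rule with the best linear rule, whose error is denoted by $\opt$. In this paper, we ask whether independence of the $p$ covariates is enough for efficient agnostic learning. That is, we look for a method that runs in time $\poly(p,1/\varepsilon)$ and has error $F(\opt)+\varepsilon$, where $F(t)\to0$ as $t\to0$ and $F$ depends neither on $p$ nor on the marginal distributions.

A simple example shows what such a method has to handle. Let $X_1,\dots,X_p$ be independent indicators of rare conditions, each present with probability $1/p$. The rule $\sgn\{\sum_i(-2)^iX_i\}$ follows the highest-ranked condition that is present. Its coefficients occupy $p$ different scales. The second moment of each covariate comes from an event of probability $1/p$, on which every outcome may be wrong. Moreover, with probability at least $1/2$, the first $p/2$ covariates vanish together.

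Without distributional assumptions, the sampling argument of \citet{KL93} gives error roughly $p\cdot\opt$, and a dimension-free bound is computationally hard under standard assumptions \citep{Dan16,Tie23}. The polynomial regression method of \citet{KKMS08} was extended to all product distributions by \citet{BOW10}. It has error $\opt+\varepsilon$, but takes time $p^{\poly(1/\varepsilon)}$. Error $\opt+\varepsilon$ is unlikely to be attainable in fully polynomial time, even for Gaussian covariates \citep{DKR23}.

Fully polynomial methods have therefore been developed one family of distributions at a time. Error $O(\opt)+\varepsilon$ is known for Gaussian and log-concave covariates \citep{ABL17,DKS18,Zhe26}. For the uniform distribution on $\{\pm1\}^p$, \citet{CKSV25} obtained error $O(\opt^{1/25})+\varepsilon$. In the work closest to ours, \citet{DIM26} improved this to $O(\opt\log^5(1/\opt))+\varepsilon$.

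These results do not reach general product distributions. The analysis of \citet{DIM26} needs three properties: the rule is approximated by one with a dimension-free margin, the tails contribute little to the second moment in any direction, and the projection on a large subspace is rarely small. None of them follows from independence, as the example above illustrates. To our knowledge, the question in the first paragraph was open for every choice of $F$, even for binary covariates with unequal frequencies.

We answer it with $F(t)=O(t^{1-\alpha})$, for any fixed $\alpha>0$. Our decomposition of the score resembles an idea from transfer learning. \citet{LPLZ20} write the target coefficient as a multiple of a pilot direction plus a remainder. They observe that the \emph{within-subspace} part is cheap to recalibrate however large it is, so that only the smallest possible \emph{against-subspace} part matters. We have no auxiliary outcomes, and we learn the pilot scores from the covariates of the observations that remain hard to classify. The pilot scores absorb all large cancellations in the unknown score. The against-subspace part then either has a dominant term, which predicts the outcome by itself, or has light tails, so that a few wrong outcomes cannot hide it.

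Several ingredients are borrowed. We combine weak rules by smooth boosting \citep{Ser03}. Our strata are a version of the density-restoring partitions of \citet{GLMWZ16} and \citet{KMR17}. Our weights are related to those of \citet{Tyl87} and \citet{For02}, which \citet{DKT21} used to remove the dependence on numerical scale under Massart noise. Separate treatment of a few low-variance directions also appears in \citet{DIM26}. The main new ingredient is a rescaling that acts only on a small subspace and on a rare set of covariate values, both found by the algorithm. The probability mass that it discounts does not grow with $p$ or with the number of scales.

Section~\ref{sec:method} describes the method, Section~\ref{sec:theory} states its guarantees, and Section~\ref{sec:diss} discusses what remains open. Complete proofs are given in the Supporting Information at the end of the paper.

\section{Agnostic learning with independent covariates}
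\label{sec:method}

We observe independent copies of $(X,Y)\in\mathbb{R}^p\times\{\pm1\}$, and write $\err(f)=\Pr\{f(X)\ne Y\}$ and $\sgn(0)=1$. Let $\mathcal C_M$ be the class of rules
\[
f(x)=\sgn\{g_1(x_1)+\dots+g_p(x_p)\},
\]
where, for each $i$, the real line can be partitioned into at most $M$ intervals on which $g_i$ is monotone. The class $\mathcal C_1$ contains all linear rules, with any intercept. If each covariate takes at most $M$ values, $\mathcal C_M$ contains all additive rules. We put $\opt=\inf_{f\in\mathcal C_M}\err(f)$.

Throughout, $C$ denotes absolute constants that may change from line to line. The method takes a target error $\varepsilon\in(0,1/2)$ and an integer $K\ge C_0\log(1/\varepsilon)$, where $C_0$ is a sufficiently large absolute constant. We set
\[
B=\frac2\varepsilon,\quad \eta=\frac{\varepsilon}{K^{133}},\quad \ell=\Big\lfloor\frac{\log(8B)}{\log K}\Big\rfloor,\quad H=2K^2,\quad d=H^{20},\quad \Lambda=H^{24},\quad \kappa=\frac1{200}.
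\]

We first make the covariates discrete. Draw $n_0=\lceil C(Mp/\eta)^2\log(2p)\rceil$ observations, and let $\Omega_i$ be the set of observed values of $X_i$. From now on, $X_i$ is rounded down to $\Omega_i$, or up to $\min\Omega_i$ if it lies below that value. Let $\Omega=\prod_i\Omega_i$ and $q=2pn_0$. A \emph{feature} is an element $a$ of the disjoint union of the $\Omega_i$. For $a\in\Omega_i$, we put $z_a(x)=1\{x_i=a\}$. A function is \emph{additive} if it is a linear combination of the $z_a$. An event is \emph{quadratic} if it is the set where a polynomial of degree at most two in the $z_a$ is positive.

From a second sample, we compute empirical frequencies $\widehat D_a$ that are all within $2/q$ of the true ones. Let $\mu$ be the product distribution on $\Omega$ with marginals
\[
\mu_a=\frac{\widehat D_a+2/q}{1+2|\Omega_i|/q}\ \ge\ \frac1q,\qquad a\in\Omega_i .
\]
A third sample, of size $N$, is the training sample. Given a distribution $\nu_0$ on the training sample, the next three steps produce a weak rule.

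\subsection{Step one: form nearly independent strata}

Reweighting destroys independence, and the first step restores it in part. A \emph{pattern} $\sigma$ is a set of features from distinct covariates. We identify it with the event that all of them occur. Start with $\mathcal R=\Omega$, and repeat the following while $\nu_0(\mathcal R)\ge1/2$.
\begin{enumerate}[label=(\alph*)]
\item Among the patterns with $|\sigma|\le\ell$ and
\begin{equation}\label{eq:pattern}
\nu_0(\sigma\cap\mathcal R)\ge K^{|\sigma|}\mu(\sigma)/2,
\end{equation}
choose one of the largest size. The empty pattern always qualifies. Put $\nu_1=\nu_0(\cdot\mid\sigma\cap\mathcal R)$ and $\mu^\sigma=\mu(\cdot\mid\sigma)$, and discard the features with $\mu^\sigma_a=0$.
\item While some remaining feature $a$ satisfies
\[
\nu_1(z_a=1\text{ and no discarded feature occurs})<\mu^\sigma_a/K,
\]
discard it.
\item The points of $\sigma\cap\mathcal R$ with no discarded feature form a \emph{stratum}. Replace $\mathcal R$ by $\mathcal R\setminus\sigma$, and restore all features for the next repetition.
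\end{enumerate}

Steps two and three treat each stratum separately. There, $\nu$ is $\nu_0$ conditioned on the stratum, $\E$ is expectation under $\nu$, and $\Omega_i$ contains only the features that were kept. The product distribution $\pi$ is $\mu^\sigma$ conditioned on the kept features. We write $\nu_a$ and $\pi_a$ for the probabilities of feature $a$, and $\E[\,\cdot\mid a]$ for conditioning on $z_a=1$. For a set $T$ of features, $\nu[T]=\sum_{a\in T}\nu_a$ and $\pi[T]=\sum_{a\in T}\pi_a$.

\subsection{Step two: learn pilot scores and weights}

A \emph{state} consists of a vector $\Phi=(\Phi^1,\dots,\Phi^r)$ of $r\le d$ additive functions, called the pilot scores, and an integer $k_a\ge0$ for each feature. Put $S=\{a:k_a>0\}$ and
\[
\psi_a=2^{-k_a},\quad k(x)=\max_{a:z_a(x)=1}k_a,\quad \phi(x)=\frac1{2^{k(x)}+\|\Phi(x)\|^2},\quad \lambda(x)=\phi(x)\|\Phi(x)\|^2,
\]
where $\|\cdot\|$ is the Euclidean norm. Thus $\phi\le1$, $\lambda\le1$, and $\phi(x)\le\psi_a$ whenever $z_a(x)=1$. For an additive function $u$, define
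\[
\|u\|_\phi^2=\E[\phi u^2],\qquad
\|u\|_\psi^2=\min\Big\{\sum_a\pi_a\psi_ag_a^2:\ u=c+\sum_ag_az_a\ \text{ on }\textstyle\prod_i\Omega_i\Big\}.
\]
The minimizing $g$ is determined by the equations $\sum_{a\in\Omega_i}\pi_a\psi_ag_a=0$, $i\le p$, and is linear in $u$. We denote its entries by $u_a$ and call them the \emph{centered coefficients}. The cost of the best decomposition of $u$ into a within-subspace and an against-subspace part is the quadratic form
\[
Q(u)=\min_{\theta\in\mathbb R^r}\big\{\|\theta\|^2+\|u-\theta^\top\Phi\|_\psi^2\big\}.
\]
The pilot scores may have exponentially large coefficients, so $Q(u)$ can be far smaller than $\|u\|_\psi^2$. With $W=(q+1)!$, our aim is a state in which
\begin{equation}\label{eq:goal}
Q(u)\le4\big(\Lambda\|u\|_\phi^2+W^{-2}\|u\|_\psi^2\big)\quad\text{for every additive }u.
\end{equation}

We also need the weights $\phi$ to discount few observations. A state is \emph{balanced} if none of the following moves applies.
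\begin{itemize}
\item \emph{Shrink.} If $\E\lambda>4d/\Lambda$, replace $\Phi$ by $\Phi/2$.
\item \emph{Raise.} If $\E[\lambda1\{k(X)=k_a\}\mid a]>6\kappa$ for some $a$, increase $k_a$ by one.
\item \emph{Lower.} If $\kappa\nu[S]>2\E\lambda$, decrease every positive $k_a$ by one.
\end{itemize}
We start from the balanced state with $r=0$ and $k=0$. We then repeat the following update, and after each update we apply the moves until the state is balanced again.
\begin{itemize}
\item \emph{Drop.} If $r=d$, rotate $\Phi$ so that its last coordinate $u$ has $\Lambda\|u\|_\phi^2\ge\|u\|_\psi^2$, and delete that coordinate.
\item \emph{Append.} If $r<d$ and some $u$ violates \eqref{eq:goal}, scale it so that $Q(u)=1/q$ and append it to $\Phi$.
\end{itemize}
We stop when $r<d$ and \eqref{eq:goal} holds. Both updates are eigenvector computations, and neither uses the outcomes.

\subsection{Step three: calibrate against the outcome}

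The candidate weak rules of a stratum are
\begin{equation}\label{eq:tests}
\pm\sqrt\phi\,\Phi^j,\qquad \pm\sqrt\phi,\qquad \pm\sqrt{\phi/\psi_a}\,z_a,\qquad \pm z_a,
\end{equation}
extended by zero outside the stratum. They take values in $[-1,1]$. The first two kinds adjust the within-subspace part and the intercept, and the last two adjust the against-subspace part. Algorithm 1 puts the steps together.

\medskip
\noindent\fbox{\begin{minipage}{0.97\textwidth}
\textbf{Algorithm 1.} Agnostic learning under a product distribution
\begin{enumerate}[itemsep=0pt]
\item Round the covariates, compute $\mu$, draw the training sample, and set $v=0$.
\item Give each training pair $(x,y)$ the weight $\min[1,\{1-yv(x)\}_+]$. If the average weight is below $1/B$, return $\widehat f=\sgn(v)$. Otherwise, normalize the weights to a distribution $\nu_0$.
\item Apply Step one to $\nu_0$, and Step two to every stratum.
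\item Among the candidates \eqref{eq:tests} of all strata, choose $h$ to maximize $\E_{\nu_0}[Yh(X)]$.
\item With $\gamma=1/(4q^{\ell+1}H^{56})$, replace $v$ by $v+(\gamma/B)h$, and return to line 2.
\end{enumerate}
\end{minipage}}

\section{Theoretical properties}
\label{sec:theory}

We make one assumption on the data.

\begin{assumption}\label{as:ind}
The covariates $X_1,\dots,X_p$ are independent.
\end{assumption}

The first lemma describes how much independence is recovered within a stratum.

\begin{lemma}\label{lem:strata}
Let $\xi=q^{-\ell-5}/(8B)$, and suppose that $\nu_0(E)\le B\{3\mu(E)+\xi\}$ for every quadratic event $E$. Then Step one produces disjoint strata, each of $\nu_0$-mass at least $q^{-\ell}/4$, with total mass at least $1/4$. Every stratum has at most $q$ features, all with $\pi_a\ge1/q$, and satisfies
\begin{enumerate}[label=\textup{(R\arabic*)},itemsep=0pt]
\item $\pi_a/H\le\nu_a\le H\pi_a$ for every feature $a$;
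\item $\E[z_az_b]\le H\pi_a\pi_b$ for all features $a\ne b$;
\item $\nu(E)\le e^H\pi(E)+q^{-5}$ for every quadratic event $E$.
\end{enumerate}
\end{lemma}

The next two lemmas concern a stratum with these properties.

\begin{lemma}\label{lem:pilot}
Step two is well defined. It stops in time $\poly(N,q,H)$ at a balanced state that satisfies \eqref{eq:goal} and is described by $\poly(q,H)$ bits.
\end{lemma}

\begin{lemma}\label{lem:cal}
Suppose that the sign of some additive function has error at most $H^{-66}$ under $\nu$. Then, at the final state of Step two, one of the candidates \eqref{eq:tests} has $\E[Yh(X)]\ge1/(qH^{56})$.
\end{lemma}

The correlation in Lemma~\ref{lem:cal} depends on the dimension, but the tolerated error does not. Boosting turns the first into running time and the second into accuracy.

\begin{theorem}\label{thm:main}
Let Assumption~\ref{as:ind} hold, let $\varepsilon\in(0,1/2)$, and let $K\ge C_0\log(1/\varepsilon)$ be an integer. If $\opt\le\varepsilon K^{-133}$, then, with probability at least $0.9$, Algorithm 1 with a suitable $N$ returns a rule with $\err(\widehat f)\le\varepsilon$. Its sample size and running time are at most
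\[
(MpK/\varepsilon)^{C\{1+\log(1/\varepsilon)/\log K\}}.
\]
\end{theorem}

The parameter $K$ trades accuracy against time. The factor $K^{133}$ pays for the dependence left within a stratum, and the exponent reflects the number of covariates fixed in Step one. Selection on a held-out sample removes the need to know $\opt$.

\begin{corollary}\label{cor:main}
Under Assumption~\ref{as:ind}, for all $\varepsilon,\delta\in(0,1/2)$, each of the following can be attained with probability at least $1-\delta$, without knowledge of $\opt$ or of the marginal distributions.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For any $\alpha\in(0,1)$, error at most $C_\alpha\opt^{1-\alpha}+\varepsilon$ in time $(Mp/\varepsilon)^{C/\alpha}\log^2(1/\delta)$, where $C_\alpha$ depends only on $\alpha$.
\item Error at most $C\,\opt\log^{133}(2/\opt)+\varepsilon$ in time $(Mp/\varepsilon)^{C\log(1/\varepsilon)/\log\log(3/\varepsilon)}\log^2(1/\delta)$.
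\end{enumerate}
\end{corollary}

\begin{remark}
Part (a) with $M=1$ answers the question of Section~\ref{sec:intro}. As a comparison, take $\opt=\varepsilon=p^{-1/2}$. The distribution-free bound is then vacuous, and polynomial regression takes time exponential in a power of $p$. Part (a) gives error $O(p^{-0.49})$ in polynomial time.
\end{remark}

\begin{remark}
Our improvement lies in the class of distributions. For the uniform distribution on $\{\pm1\}^p$ and for log-concave distributions, the bounds of \citet{DIM26} and \citet{Zhe26} are sharper than Corollary~\ref{cor:main}.
\end{remark}

\section{Discussion}
\label{sec:diss}

We have shown that independence of the covariates suffices for agnostic learning of linear and additive rules in fully polynomial time, with an error that is almost linear in $\opt$. The result concerns what can be computed in principle. The exponents are large and have not been optimized, and we report no numerical experiments.

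One open question is whether error $O(\opt)+\varepsilon$, or the error in Corollary~\ref{cor:main}(b), can be reached in polynomial time for every product distribution. In our method, the only super-polynomial cost comes from the number of covariates fixed in Step one. It would also be useful to return a rule that is itself linear, and to allow corruption of the covariates as well as of the outcome.

\appendix
\begin{center}{\large\bf Supporting Information}\end{center}

Since $C_0$ is large, $K$ and $H$ exceed any absolute constant that we need. Besides the inequalities of Bernstein, Hoeffding and Dvoretzky--Kiefer--Wolfowitz, we use two standard facts. First, for a class of events of VC dimension $D$, a sample of size $CD/\xi^2$ estimates all their probabilities within $\xi$, with probability $0.99$. Second, if $G$ is $1$-Lipschitz and $\omega\sim N(0,sI)$, then $\mathrm{var}\{G(\omega)\}\le s$ and $\Pr\{G(\omega)\le\E G(\omega)-t\}\le e^{-t^2/(2s)}$.

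\section{Proof of Lemma~\ref{lem:strata}}

A quadratic event stays quadratic if we also require certain features to be present or absent: subtract from its polynomial a large multiple of the number of violated requirements.

If $|\sigma|\le\ell+2$, then $\xi\le\mu(\sigma)$, so $\nu_0(\sigma)\le4B\mu(\sigma)$. Because $K^{\ell+1}>8B$, no pattern of size $\ell+1$ or $\ell+2$ satisfies \eqref{eq:pattern}. Thus \eqref{eq:pattern} holds for the chosen $\sigma$ and fails for its extensions by one or two features. It follows that, for $a\ne b$,
\begin{equation}\label{eq:spread}
\nu_1(z_a=1)\le K\mu^\sigma_a,\qquad \nu_1(z_a=z_b=1)\le K^2\mu^\sigma_a\mu^\sigma_b .
\end{equation}
Also, $\nu_0(\sigma\cap\mathcal R)\ge\mu(\sigma)/2\ge q^{-\ell}/2$. Hence, for quadratic $E$,
\begin{equation}\label{eq:dom}
\nu_1(E)\le6B\mu^\sigma(E)+q^{-5}/4 .
\end{equation}

Let $m$ be the sum of $\mu^\sigma_a$ over the features discarded so far, and let $E_0$ be the event that none of them occurs. The rule in (b) gives $\nu_1(E_0)\ge1-m/K$, while \eqref{eq:dom} gives $\nu_1(E_0)\le6Be^{-m}+1/4$. Put $L=\log(48B)$, so that $K\ge2(L+1)$. If $m$ ever reached $L$, then at the first such time $m\le L+1$, and we would have $1/2\le\nu_1(E_0)\le3/8$. Therefore $m<L$ and $\nu_1(E_0)\ge1/2$ throughout. The sets $\sigma\cap\mathcal R$ are disjoint and have total mass above $1/2$, which proves the claims on the masses.

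By \eqref{eq:spread}, the kept features of any one covariate have total $\mu^\sigma$-mass at least $1/(2K)$. So $1/q\le\mu^\sigma_a\le\pi_a\le2K\mu^\sigma_a$ for every kept $a$. The stopping rule in (b) gives $\nu_a\ge\mu^\sigma_a/K\ge\pi_a/H$. The upper bounds in (R1) and (R2) follow from \eqref{eq:spread} and $\nu\le2\nu_1$. Finally, \eqref{eq:dom} applied to $E\cap E_0$ gives $\nu(E)\le12B\pi(E)+q^{-5}$, and $12B\le e^H$. \qed

\section{Properties of balanced states}

By (R1) and (R2),
\begin{equation}\label{eq:cond}
\E[z_b\mid a]\le H^2\pi_b\qquad(b\ne a).
\end{equation}

\begin{lemma}\label{lem:mom}
Let $u=\sum_ag_az_a$ with $|g_a|\le1$, $\sum_a\pi_ag_a^2\le2$ and $|\sum_a\pi_ag_a|\le2$. Then $\E u^4\le CH^4$, and $\E[u^4\mid a]\le CH^4$ for every $a$.
\end{lemma}

\begin{proof}
Under $\pi(\cdot\mid a)$, the function $u$ is a sum of independent terms bounded by one, with variance at most $2$ and mean at most $4$ in absolute value. Bernstein's inequality gives $\pi(|u|>s\mid a)\le Ce^{-s/C}$. By (R1) and (R3),
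\[
\nu(|u|>s\mid a)\le CHe^{H-s/C}+Hq^{-4}.
\]
Since $|u|\le p\le q$, it remains to integrate the minimum of this bound and one against $4s^3\,ds$ over $[0,q]$. The unconditional bound is proved in the same way.
\end{proof}

\begin{lemma}\label{lem:bal}
A balanced state has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\pi[S]\le CH^{-3}$, $\nu(\phi\ge1/2)\ge0.9$, and $\nu(\phi\ge\psi_a/2\mid a)\ge0.9$ for every $a$.
\item If $u=c+\sum_au_az_a$ with centered coefficients, then, for every $a$,
\[
|c|\le2\|u\|_\phi+CH\|u\|_\psi,\qquad \E\big[\sqrt\phi\,|u-u_a|\ \big|\ a\big]\le2\|u\|_\phi+CH^2\|u\|_\psi .
\]
\item The centered coefficient vectors $\Phi_a\in\mathbb R^r$ satisfy, for all $a$ and $\theta$,
\begin{equation}\label{eq:flat}
\sqrt{\psi_a}\,|\theta^\top\Phi_a|\le CH^2\big(\|\theta\|+\|\theta^\top\Phi\|_\psi\big).
\end{equation}
\end{enumerate}
\end{lemma}

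\begin{proof}
(i) Since Shrink and Lower do not apply, $\E\lambda\le4H^{-4}$ and $\nu[S]\le CH^{-4}$. The first claim follows from (R1). The second follows from $\phi=2^{-k(X)}(1-\lambda)$ and Markov's inequality. Given $a$, the event $k(X)>k_a$ has probability at most $H^2\pi[S]\le0.04$, by \eqref{eq:cond}. Since Raise does not apply, the event $\{k(X)=k_a,\ \lambda>1/2\}$ has conditional probability at most $12\kappa=0.06$. This proves the third claim.

(ii) Put $R=\|u\|_\psi$ and $T=S\cup\{a:|u_a|>R\}$, so that $\pi[T]\le2$. By centering and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:split}
\Big|\sum_{a\notin T}\pi_au_a\Big|=\Big|\sum_{a\in T}\pi_a\psi_au_a\Big|\le\sum_{a\in T}\pi_a\sqrt{\psi_a}\,|u_a|\le\sqrt2R .
\end{equation}
After scaling by $R$, Lemma~\ref{lem:mom} shows that $\sum_{b\notin T}u_bz_b$ has $L_4$ norm at most $CHR$, both unconditionally and given any feature. For the other terms, we use $\sqrt\phi\,|u_b|z_b\le\sqrt{\psi_b}\,|u_b|z_b$. By (R1) and \eqref{eq:split}, the sum of these bounds over $b\in T$ has mean at most $\sqrt2HR$. By \eqref{eq:cond}, their sum over $b\in T\setminus\{a\}$ has mean at most $\sqrt2H^2R$ given $a$. Hence
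\[
\E[\sqrt\phi\,|u-c|]\le CHR,\qquad \E[\sqrt\phi\,|u-c-u_a|\mid a]\le CH^2R .
\]
Both claims follow, because $\E\sqrt\phi\ge1/2$ by (i).

(iii) For $u=\theta^\top\Phi$, we have $\sqrt\phi\,|u|\le\|\theta\|$ everywhere. By (i), $\E[\sqrt\phi\mid a]\ge\sqrt{\psi_a}/2$. Multiply $|u_a|\le|u|+|u-u_a|$ by $\sqrt\phi$, take the mean given $a$, and apply (ii).
\end{proof}

The next lemma shows that fewer than $d$ pilot scores are ever needed. It is similar in spirit to the level-$d$ inequalities for global functions \citep{KLLM24}, but we need it with weights and prove it directly.

\begin{lemma}\label{lem:dim}
In a balanced state with $r=d$, some unit vector $\theta$ has $\Lambda\|\theta^\top\Phi\|_\phi^2\ge\|\theta^\top\Phi\|_\psi^2$.
\end{lemma}

\begin{proof}
Suppose not. Then an invertible linear image $A$ of $\Phi$ satisfies
\[
\sum_a\pi_a\psi_aA_aA_a^\top=I_d,\qquad \E[\phi AA^\top]\preceq I_d/\Lambda .
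\]
Call $\pi_a\psi_a\|A_a\|^2$ the energy of feature $a$. The total energy is $d$.

\emph{Large coefficients carry little energy.} Let $\mathcal H=\{a:\psi_a\|A_a\|^2>\sqrt d\}$ have total energy $\mathcal E$. Then $\pi[\mathcal H]\le\mathcal E/\sqrt d\le\sqrt d$. Put $A'=\sum_{a\in\mathcal H}A_az_a$. We have $\sum_{a,b}\pi_a\pi_b\psi_a\psi_b(A_a^\top A_b)^2=d$. Hence (R1), (R2) and the Cauchy--Schwarz inequality give
\[
\E[\phi\|A'\|^2]\le Hd+H\sum_{a,b\in\mathcal H}\pi_a\pi_b\sqrt{\psi_a\psi_b}\,|A_a^\top A_b|\le Hd+H\pi[\mathcal H]\sqrt d\le2Hd .
\]
The function $u=A_a^\top A$ has $u_a=\|A_a\|^2$ and $\|u\|_\phi\le\|u\|_\psi=\|A_a\|$. By Lemma~\ref{lem:bal}(i) and (ii),
\[
\E[\phi A_a^\top A\mid a]\ge0.45\,\psi_a\|A_a\|^2-CH^2\sqrt{\psi_a}\,\|A_a\| .
\]
Multiply by $\nu_a$ and sum over $\mathcal H$. Since $\sum_{a\in\mathcal H}\pi_a\sqrt{\psi_a}\|A_a\|\le d^{3/4}$, we obtain
\[
0.45\,\mathcal E/H-CH^3d^{3/4}\le\E[\phi A^\top A']\le d\sqrt{2H/\Lambda}.
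\]
With $d=H^{20}$, this yields $\mathcal E\le Cd/H\le d/100$.

\emph{Small coefficients have a large variance.} Let $\mathcal N=\mathcal H\cup S$. Its energy is at most $\mathcal E+\pi[S]\sqrt d\le d/50$, and $\pi[\mathcal N]\le\sqrt d/50$. Let $\mathcal L_i=\Omega_i\setminus\mathcal N$ have energy $L_i$, and note that $L_i\le\sqrt d$. By centering, $\|\sum_{a\in\mathcal L_i}\pi_aA_a\|^2$ is at most the energy of $\mathcal N\cap\Omega_i$. Therefore
\begin{align}
\sum_i\sum_{a,b\in\mathcal L_i}\pi_a\pi_b\|A_a-A_b\|^2
&=2\sum_i\Big\{(1-\pi[\mathcal N\cap\Omega_i])L_i-\Big\|\sum_{a\in\mathcal L_i}\pi_aA_a\Big\|^2\Big\}\notag\\
&\ge2(0.98-0.02-0.02)d\ \ge\ d.\label{eq:var}
\end{align}

\emph{A small-ball bound.} Let $s=d^{-1/2}$ and $\omega\sim N(0,sI_d)$, and define $G\ge0$ by
\[
G(\omega)^2=\sum_i\sum_{a,b\in\mathcal L_i}\pi_a\pi_b\sin^2\{\omega^\top(A_a-A_b)/2\}.
\]
Under $\pi$, the characteristic function of $A$ is a product over the covariates. Applying $|\chi|\le\exp\{-(1-|\chi|^2)/2\}$ to each factor bounds its modulus at $\omega$ by $\exp\{-G(\omega)^2\}$. Averaging over $\omega$ gives
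\[
\E_\pi\exp(-s\|A\|^2/2)\le\E_\omega\exp\{-G(\omega)^2\}.
\]
Each difference $\Delta=A_a-A_b$ in $G$ has $s\|\Delta\|^2\le4$, so
\[
\E_\omega\sin^2(\omega^\top\Delta/2)=(1-e^{-s\|\Delta\|^2/2})/2\ge s\|\Delta\|^2/10 .
\]
By \eqref{eq:var}, $\E_\omega G^2\ge\sqrt d/10$. The function $G$ is $1$-Lipschitz, because $\sum_{a\notin\mathcal N}\pi_aA_aA_a^\top\preceq I_d$. Thus $\E_\omega G\ge0.3d^{1/4}$, and $G\ge0.2d^{1/4}$ except with probability $e^{-d/200}$. It follows that $\E_\pi\exp(-s\|A\|^2/2)\le2e^{-\sqrt d/25}$, and so
\[
\pi(\|A\|^2<d/25)\le2e^{-\sqrt d/50}.
\]
By (R3), the same event has $\nu$-probability below $1/2$. On the other hand, $\E[\phi\|A\|^2]\le d/\Lambda$ and Lemma~\ref{lem:bal}(i) give it $\nu$-probability at least $0.9-50/\Lambda$. This is a contradiction.
\end{proof}

\section{Proof of Lemma~\ref{lem:pilot}}

Lemma~\ref{lem:dim} shows that Drop is always possible. For a state, let $\Gamma=\sum_a\pi_a\psi_a\Phi_a\Phi_a^\top$, so that $\theta^\top\Gamma\theta=\|\theta^\top\Phi\|_\psi^2$. In the order of positive semidefinite matrices, $\Gamma$ is nondecreasing in $\psi$. Define
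\begin{align*}
U&=\E\log\big(1+2^{-k(X)}\|\Phi\|^2\big)+\kappa\sum_a\nu_ak_a,\\
V&=\log\det(I+\Gamma)-\log\det(I+W^{-2}\Gamma),
\end{align*}
and $F=U-V/\Lambda$. The quantity $V$ is nondecreasing in $\Gamma$ and lies in $[0,2d\log W]$. Initially $F=0$, and always $F\ge-2d\log W/\Lambda$.

\emph{Effect of the updates.} By the Schur complement formula, appending any $u$ multiplies $\det(I+\Gamma)$ by $1+Q(u)$. It multiplies $\det(I+W^{-2}\Gamma)$ by a number between $1$ and $1+W^{-2}\|u\|_\psi^2$. It increases $U$ by $\E\log(1+\phi u^2)\le\|u\|_\phi^2$. Hence Append changes $F$ by at most
\[
\frac1\Lambda\Big\{\Lambda\|u\|_\phi^2+W^{-2}\|u\|_\psi^2-\log(1+1/q)\Big\}\le\frac1\Lambda\Big(\frac1{4q}-\frac1{2q}\Big)=-\frac1{4q\Lambda}.
\]
A rotation does not change $F$. Deleting the coordinate $u$ decreases $U$ by $-\E\log(1-\phi u^2)\ge\|u\|_\phi^2$, and decreases $V$ by at most $\|u\|_\psi^2$. So Drop does not increase $F$.

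Inequality \eqref{eq:flat} holds before an update, since the state is balanced. It still holds just after the update, with a larger absolute constant. This is clear for Drop. For Append, write $u=\theta_u^\top\Phi+b$ with $\|\theta_u\|^2+\|b\|_\psi^2=1/q$. Then $\psi_ab_a^2\le1/(q\pi_a)\le1$. For a combination
\[
\theta^\top\Phi+\beta u=(\theta+\beta\theta_u)^\top\Phi+\beta b,
\]
apply \eqref{eq:flat} to $\theta+\beta\theta_u$. This vector has norm at most $\|\theta\|+|\beta|$, and $\|(\theta+\beta\theta_u)^\top\Phi\|_\psi\le\|\theta^\top\Phi+\beta u\|_\psi+|\beta|$.

\emph{Balancing terminates.} Let $(\Phi^\circ,k^\circ)$ be the state just after an update, and mark its quantities by $\circ$. During balancing, the state has the form $(2^{-j}\Phi^\circ,k)$. Put
\[
J=U+\kappa\sum_a\nu_a(k_a-k_a^\circ)_++2jd/\Lambda .
\]
Multiplying $2^{-k(x)}\|\Phi(x)\|^2$ by a factor $c>0$ changes the logarithm in $U$ by
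\[
\log\{1+(c-1)\lambda(x)\}\le(c-1)\lambda(x).
\]
We use this with $c=1/4$, $1/2$ and $2$. Shrink decreases $J$ by at least $\frac34\E\lambda-2d/\Lambda\ge d/\Lambda$. Raise decreases it by at least $3\kappa\nu_a-2\kappa\nu_a$. Lower decreases it by at least $\kappa\nu[S]-\E\lambda\ge\kappa\nu[S]/2$, and applies only if $S$ is nonempty. Since $\nu_a\ge1/(qH)$ and $J\ge0$, balancing ends after at most $U^\circ\poly(q,H)$ moves, with $J\le U^\circ$.

\emph{Balancing does not increase $F$.} We claim that
\begin{equation}\label{eq:vol}
V\ge V^\circ-2jd-CH^4\sum_a\pi_a(k_a-k_a^\circ)_+ .
\end{equation}
By monotonicity, we may replace $k$ by $\max(k,k^\circ)$. Then $\Gamma\preceq\Gamma^\circ$, so the second determinant in $V$ has not increased. The factor $2^{-j}$ lowers $\log\det(I+\Gamma)$ by at most $jd\log4\le2jd$. It remains to bound the change in $\log\det(I+\Gamma)$ when $j=0$.

For $a\in\Omega_i$, let $y_a=(\Phi_a^\circ,e_i)\in\mathbb R^{r+p}$, where $e_i$ is the $i$th unit vector. With $w_a=\pi_a\psi_a$, put
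\[
\Sigma(w)=\begin{pmatrix}I_r&0\\0&0\end{pmatrix}+\sum_aw_ay_ay_a^\top .
\]
The Schur complement formula gives $\det\Sigma(w)=\det(I+\Gamma)\prod_i\sum_{a\in\Omega_i}w_a$, and the last product is nonincreasing in $k$. By the Cauchy--Binet formula, $\det\Sigma(w)$ is a polynomial in $w$ with nonnegative coefficients. Its logarithm is therefore convex in $k$, and
\[
\log\det\Sigma(w)\ge\log\det\Sigma(w^\circ)-\log2\sum_a(k_a-k_a^\circ)\,w_a^\circ y_a^\top\Sigma(w^\circ)^{-1}y_a .
\]
The matrix $\Sigma(w^\circ)$ is block diagonal, by centering. Using \eqref{eq:flat} and $\pi[S^\circ]\le1/2$, we find
\[
w_a^\circ y_a^\top\Sigma(w^\circ)^{-1}y_a\le\pi_a\big\{\psi_a^\circ\,\Phi_a^{\circ\top}(I+\Gamma^\circ)^{-1}\Phi_a^\circ+2\big\}\le CH^4\pi_a .
\]
This proves \eqref{eq:vol}. Since $CH^4\pi_a/\Lambda\le\kappa\nu_a$, we conclude that $F\le J-V^\circ/\Lambda\le F^\circ$ throughout the balancing.

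\emph{Running time.} It follows that $F\le0$ and $U\le2\log W$ at all times. There are at most $8qd\log W$ Append updates, and no more Drop updates than that. So the total number of updates and moves is $\poly(q,H)$, and the bound on $U$ gives $k_a\le\poly(q,H)$.

An appended function $u=\theta_u^\top\Phi+b$ has $\|\theta_u\|\le1$, $|b_a|\le2^{k_a/2}$ and $\|b\|_\phi\le2$. By Lemma~\ref{lem:bal}(ii), the intercept of $b$ is at most $CH$. Thus all values of $\Phi$ stay below $2^{\poly(q,H)}$, and on this range $F$ is Lipschitz in $\Phi$ with constant $2^{\poly(q,H)}$. We may therefore round the coefficients of $\Phi$ to $\poly(q,H)$ bits after each update, preserving \eqref{eq:flat} and changing $F$ by at most $1/(16q\Lambda)$. This at most doubles the bound on the number of updates. \qed

\section{Proof of Lemma~\ref{lem:cal}}

Let $f$ be the given rule and $\zeta=H^{-66}$. The linear system $f(x)\sum_ag_az_a(x)\ge1$, $x\in\prod_i\Omega_i$, is feasible. By Cramer's rule, it has a solution with $|g_a|\le q!$. So $f=\sgn(t)$ for an additive $t$ with $1\le|t|\le W$.

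\emph{Unreliable features are rare.} Let $S_0$ be the set of features with $\nu(Y\ne f\mid a)>0.1$, and put $m=\nu[S_0]$. By (R1) and (R2), $\E(\sum_{a\in S_0}z_a)^2\le m+H^3m^2$. By the Cauchy--Schwarz inequality,
\[
0.01m^2\le\Big(\E\Big[1\{Y\ne f\}\sum_{a\in S_0}z_a\Big]\Big)^2\le\zeta(m+H^3m^2).
\]
Hence $\nu[S_0]\le200\zeta$ and $\pi[S_0]\le200H\zeta$. For any $s=\sum_{a\in S_0}c_az_a$, Lemma~\ref{lem:bal}(i), (R1) and (R2) now give
\begin{equation}\label{eq:sparse}
\|s\|_\phi^2\ge\frac{0.45}H\sum_{a\in S_0}\pi_a\psi_ac_a^2-H\Big(\sum_{a\in S_0}\pi_a\sqrt{\psi_a}\,|c_a|\Big)^2\ge\frac{\|s\|_\psi^2}{8H}.
\end{equation}

\emph{Decomposing the score.} Choose such an $s$ to minimize $\|t-s\|_\phi$, and put $\tau=t-s$ and $\rho=\|\tau\|_\phi$. With probability at least $0.8$, we have $\tau=t$ and $\phi\ge1/2$. So $\rho^2\ge0.4$. As $s$ is an orthogonal projection of $t$, we have $\|s\|_\phi\le W$. Also $\|t\|_\psi^2\le\mathrm{var}_\pi(t)\le W^2$. With \eqref{eq:sparse}, these bounds give $W^{-2}\|\tau\|_\psi^2\le16H\le\Lambda\rho^2$. By \eqref{eq:goal}, $Q(\tau)\le R^2$, where $R=\sqrt{8\Lambda}\,\rho$. Thus
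\[
\tau=\theta^\top\Phi+b,\qquad b=c+\sum_ab_az_a,\qquad \|\theta\|\le R,\quad\|b\|_\psi\le R .
\]
Moreover, $\|b\|_\phi\le\rho+\|\theta\|\le2R$, so $|c|\le CHR$ by Lemma~\ref{lem:bal}(ii).

\emph{Case 1: some $a\notin S_0$ has $\sqrt{\psi_a}\,|b_a|>H^3R$.} Condition on $a$. Lemma~\ref{lem:bal}(ii) gives $\E[\sqrt\phi\,|\tau-b_a|\mid a]\le CH^2R$, so $\sqrt\phi\,|\tau-b_a|\le H^3R/2$ with probability at least $0.99$. With probability at least $0.9$, we have $\phi\ge\psi_a/2$, and then $\sqrt\phi\,|b_a|>H^3R/2$. By \eqref{eq:cond}, no feature of $S_0$ occurs with probability at least $0.99$, and then $\tau=t$. On the intersection of these events, $f=\sgn(b_a)$. Since $a\notin S_0$, we have $Y=\sgn(b_a)$ with conditional probability at least $0.78$. Therefore $|\E[Yz_a]|\ge\nu_a/2\ge1/(2qH)$.

\emph{Case 2: $\sqrt{\psi_a}\,|b_a|\le H^3R$ for all $a\notin S_0$.} Let
\[
Z=\sqrt\phi\,\Big(\theta^\top\Phi+c+\sum_{a\notin S_0}b_az_a\Big),
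\]
and write $\|Z\|_j$ for its $L_j(\nu)$ norms. The function in parentheses differs from $t$ by a combination of the $z_a$ with $a\in S_0$. This has two consequences. First, $\|Z\|_2\ge\rho$, by the choice of $s$. Second, $\nu(YZ\le0)\le\zeta+\nu[S_0]\le201\zeta$.

Put $T=S\cup S_0\cup\{a:|b_a|>R\}$, so that $\pi[T]\le2$. Then
\[
|Z|\le R+|c|+\Big|\sum_{a\notin T}b_az_a\Big|+H^3R\sum_{a\in T}z_a .
\]
Lemma~\ref{lem:mom} applies to $\sum_{a\in T}z_a$. By the calculation in \eqref{eq:split}, it also applies to $R^{-1}\sum_{a\notin T}b_az_a$. Hence $\|Z\|_4\le CH^4R\le CH^{16}\|Z\|_2$. H\"older's inequality gives $\|Z\|_1\ge\|Z\|_2^3/\|Z\|_4^2\ge\|Z\|_2/(CH^{32})$, and so
\[
\E[YZ]\ge\|Z\|_1-2\sqrt{201\zeta}\,\|Z\|_2\ge H^{-33}\rho .
\]
Finally, $Z$ is a linear combination of the candidates \eqref{eq:tests}. The absolute values of its coefficients sum to at most $\sqrt dR+CHR+qH^3R\le qH^{23}\rho$. One candidate therefore has correlation at least $1/(qH^{56})$ with $Y$. \qed

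\section{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $f\in\mathcal C_M$ with $\err(f)\le2\eta$. Each of the five sampling events below has probability at least $0.99$.

\emph{Rounding.} By the Dvoretzky--Kiefer--Wolfowitz inequality, for all $i$, every interval that contains no point of $\Omega_i$ has $X_i$-probability at most $\eta/(3Mp)$. Fix such sets $\Omega_i$, and round the covariates one at a time. Given the other covariates, rounded or not, the set of $x_i$ with $f=1$ is a union of at most $M$ intervals. Membership in it is determined by $2M$ upward half-lines. Rounding moves $X_i$ out of such a half-line only if $X_i$ lies in an initial segment of it that contains no point of $\Omega_i$. Rounding moves $X_i$ into one only if $X_i<\min\Omega_i$. By independence, the value of $f$ changes with probability at most $(2M+1)\eta/(3Mp)\le\eta/p$. So $f$ applied to the rounded covariates has error at most $3\eta$, and it is the sign of an additive function on $\Omega$. For $N\ge C/\eta^2$, its training error is at most $4\eta$.

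\emph{Domination.} A second sample of size $Cq^2\log q$ gives the required accuracy of $\widehat D$. Each feature then has probability at most $(1+1/p)\mu_a$. By independence, the law of the rounded covariates is at most $(1+1/p)^p\mu\le3\mu$. Quadratic events have VC dimension at most $(q+1)^2$. So, for $N\ge Cq^2/\xi^2$, every quadratic event $E$ has training frequency at most $3\mu(E)+\xi$.

\emph{Boosting.} Each distribution $\nu_0$ in Algorithm 1 is at most $B$ times the empirical distribution. Hence Lemma~\ref{lem:strata} applies, and $f$ has error at most $4\eta B$ under $\nu_0$. On some stratum, its error is at most $16\eta B=32K^{-133}\le H^{-66}$. By Lemmas~\ref{lem:strata}--\ref{lem:cal}, the selected $h$ has $\E_{\nu_0}[Yh]\ge\gamma$.

Let $\Psi(u)=\int_u^\infty\min\{1,(1-s)_+\}\,ds$. This function is nonnegative, has a $1$-Lipschitz derivative, and equals $1/2$ at zero. While the average weight is at least $1/B$, each round lowers the training average of $\Psi\{Yv(X)\}$ by at least $(\gamma/B)^2-(\gamma/B)^2/2$. So there are at most $(B/\gamma)^2$ rounds. A misclassified pair has weight one, and thus the final training error is below $1/B=\varepsilon/2$.

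\emph{Generalization.} A stratum is described by at most $4q^\ell$ patterns and one set of features. By Lemma~\ref{lem:pilot}, given the sets $\Omega_i$, the rule $\widehat f$ is described by $L_0=(qKB)^{C(\ell+1)}$ bits, and $L_0$ does not depend on $N$. For $N\ge CL_0/\varepsilon^2$, Hoeffding's inequality and a union bound give $\err(\widehat f)\le\varepsilon$.

All requirements on $N$, and the running time, are bounded by $(qKB)^{C(\ell+1)}$. Since $q=\poly(MpK/\varepsilon)$, this is the stated bound. We abort any run that exceeds it.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For each power of two $\varepsilon'\in[\varepsilon/4,1/4]$, run Algorithm 1 independently $C\log(1/\delta)$ times with target $\varepsilon'$ and the value of $K$ given below. Among the returned rules and the two constant rules, choose the best on a held-out sample. If there are $n_1$ rules, a held-out sample of size $C\varepsilon^{-2}\log(n_1/\delta)$ suffices for the following: with probability at least $1-\delta$, the chosen rule has error at most $\varepsilon'+\varepsilon/2$, where $\varepsilon'$ is the smallest target to which Theorem~\ref{thm:main} applies. If it applies to none, then $\opt$ is bounded below by a constant, depending only on $\alpha$ in (a), and the claim is trivial.

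For (a), take $K=\lceil\max\{(\varepsilon')^{-\alpha/133},C_0\log(1/\varepsilon')\}\rceil$. Then $K^{133}\le C_\alpha(\varepsilon')^{-\alpha}$, and the exponent in Theorem~\ref{thm:main} is at most $C/\alpha$. The theorem applies once $\varepsilon'\ge(C_\alpha\opt)^{1/(1+\alpha)}$, and $1/(1+\alpha)\ge1-\alpha$. For (b), take $K=\lceil C_0\log(1/\varepsilon')\rceil$. The theorem then applies once $\varepsilon'\ge C\,\opt\log^{133}(2/\opt)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem[Awasthi et~al.(2017)]{ABL17}
Awasthi, P., Balcan, M.-F., and Long, P.~M. (2017). The power of localization for efficiently learning linear separators with noise. \emph{Journal of the ACM}, 63.

\bibitem[Blais et~al.(2010)]{BOW10}
Blais, E., O'Donnell, R., and Wimmer, K. (2010). Polynomial regression under arbitrary product distributions. \emph{Machine Learning}, 80.

\bibitem[Chandrasekaran et~al.(2025)]{CKSV25}
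Chandrasekaran, G., Klivans, A.~R., Stavropoulos, K., and Vasilyan, A. (2025). A fully polynomial-time algorithm for robustly learning halfspaces over the hypercube. arXiv:2511.07244.

\bibitem[Daniely(2016)]{Dan16}
Daniely, A. (2016). Complexity theoretic limitations on learning halfspaces. In \emph{STOC}.

\bibitem[Diakonikolas et~al.(2026)]{DIM26}
Diakonikolas, I., Iakovidis, G., and Ma, M. (2026). Near-optimal robust learning of halfspaces over the hypercube. arXiv:2612.31815.

\bibitem[Diakonikolas et~al.(2023)]{DKR23}
Diakonikolas, I., Kane, D.~M., and Ren, L. (2023). Near-optimal cryptographic hardness of agnostically learning halfspaces and ReLU regression under Gaussian marginals. In \emph{ICML}.

\bibitem[Diakonikolas et~al.(2018)]{DKS18}
Diakonikolas, I., Kane, D.~M., and Stewart, A. (2018). Learning geometric concepts with nasty noise. In \emph{STOC}.

\bibitem[Diakonikolas et~al.(2021)]{DKT21}
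Diakonikolas, I., Kane, D.~M., and Tzamos, C. (2021). Forster decomposition and learning halfspaces with noise. In \emph{NeurIPS}.

\bibitem[Forster(2002)]{For02}
Forster, J. (2002). A linear lower bound on the unbounded error probabilistic communication complexity. \emph{Journal of Computer and System Sciences}, 65.

\bibitem[G\"o\"os et~al.(2016)]{GLMWZ16}
G\"o\"os, M., Lovett, S., Meka, R., Watson, T., and Zuckerman, D. (2016). Rectangles are nonnegative juntas. \emph{SIAM Journal on Computing}, 45.

\bibitem[Kalai et~al.(2008)]{KKMS08}
Kalai, A.~T., Klivans, A.~R., Mansour, Y., and Servedio, R.~A. (2008). Agnostically learning halfspaces. \emph{SIAM Journal on Computing}, 37.

\bibitem[Kearns and Li(1993)]{KL93}
Kearns, M. and Li, M. (1993). Learning in the presence of malicious errors. \emph{SIAM Journal on Computing}, 22.

\bibitem[Keevash et~al.(2024)]{KLLM24}
Keevash, P., Lifshitz, N., Long, E., and Minzer, D. (2024). Hypercontractivity for global functions and sharp thresholds. \emph{Journal of the American Mathematical Society}, 37.

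\bibitem[Kothari et~al.(2017)]{KMR17}
Kothari, P.~K., Meka, R., and Raghavendra, P. (2017). Approximating rectangles by juntas and weakly-exponential lower bounds for LP relaxations of CSPs. In \emph{STOC}.

\bibitem[Liang et~al.(2020)]{LPLZ20}
Liang, M., Park, J., Lu, Q., and Zhong, X. (2020). Robust and flexible learning of a high-dimensional classification rule using auxiliary outcomes. arXiv:2011.05493.

\bibitem[Servedio(2003)]{Ser03}
Servedio, R.~A. (2003). Smooth boosting and learning with malicious noise. \emph{Journal of Machine Learning Research}, 4.

\bibitem[Tiegel(2023)]{Tie23}
Tiegel, S. (2023). Hardness of agnostically learning halfspaces from worst-case lattice problems. In \emph{COLT}.

\bibitem[Tyler(1987)]{Tyl87}
Tyler, D.~E. (1987). A distribution-free M-estimator of multivariate scatter. \emph{Annals of Statistics}, 15.

\bibitem[Zheng(2026)]{Zhe26}
Zheng, Z. (2026). Proper agnostic learning of affine halfspaces under log-concave marginals. arXiv:2611.04344.

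\end{thebibliography}
\end{document}
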